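# Orbital stability of steady vortex rings of arbitrary cross-section

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cao, Qin, Yu, Zhan and Zou proved that sufficiently thin uniform vortex rings are orbitally stable. We remove both thinness and uniformity. Every steady ring with positive flux constant and Morse index one is orbitally stable, with a square-root rate, and is locally determined by its conserved quantities. This applies to all maximizers of the Fraenkel–Berger problem with positive flux. It also gives a stable uniform ring with toroidal core for every strength, speed and positive flux. For convex vorticity functions we obtain global uniqueness results.

## 1. Introduction

### 1.1 Setting

Let $\Pi=\{x=(r,z):r>0\}$, $d\nu=r\,dr\,dz$ and $\mathcal L=-r^{-1}\operatorname{div}(r^{-1}\nabla)$. Let $H$ be the Hilbert completion of $C_c^\infty(\Pi)$ for $\|u\|^2=\int r^{-2}|\nabla u|^2d\nu$. The inverse of $\mathcal L$ is $\mathcal G\zeta=\int G(\cdot,x')\zeta(x')\,d\nu(x')$, where
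$$
G=\frac{rr'}{2\pi}\int_0^\pi\frac{\cos\vartheta}{\varrho}\,d\vartheta
=\frac{r^2r'^2}{2\pi}\int_0^\pi\frac{\sin^2\vartheta}{\varrho^3}\,d\vartheta,
\qquad \varrho^2=r^2+r'^2-2rr'\cos\vartheta+(z-z')^2. \tag{1.1}
$$
In an axisymmetric Euler flow without swirl, $\zeta=\omega^\theta/r$ is transported by the velocity with stream function $\mathcal G\zeta$. The $L^2(\mathbb R^3)$ norm of this velocity is $\sqrt{2\pi}\,\|\mathcal G\zeta\|$. Put
$$
E=\tfrac12\|\mathcal G\zeta\|^2,\quad P=\tfrac12\int r^2\zeta\,d\nu,\quad \kappa=\int\zeta\,d\nu,\quad
\|\zeta\|_X=\|(1+r^2)\zeta\|_{L^1(\nu)}+\|\zeta\|_{L^2(\nu)},
$$
and $\zeta^\tau(r,z)=\zeta(r,z+\tau)$.

Call $\zeta_0$ *admissible* if $0\le\zeta_0\in X$ and $\zeta_0,r\zeta_0\in L^\infty$. Such data generate a unique weak solution $0\le\zeta\in C([0,\infty);X)$, which conserves $E$, $P$ and the $\nu$-distribution function [5, Lemma 3.4].

A *vorticity function* is a function $f$ with the following properties.

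- It vanishes on $(-\infty,0]$, and is positive, nondecreasing and locally Lipschitz on $(0,\infty)$.
- For some $\gamma\in(0,1)$ and $p\ge1$, we have $f'(t)\le Ct^{\gamma-1}$ on $(0,1)$ and $f(t)\le C(1+t)^p$ for $t>0$.

A jump $f_0=f(0+)>0$ is allowed. Examples are $\lambda t_+^a$ for every $a>0$, and the *uniform* case $f=\lambda\mathbf 1_{(0,\infty)}$. Let $F(t)=\int_0^tf$, and let $F^*$ be its convex conjugate.

Given a speed $W>0$ and a flux $k>0$, set $q=k+\frac12Wr^2$. A *ring with data* $(f,W,k)$ is a nonzero bounded function $\zeta_*$, compactly supported in $\Pi$, even in $z$ and nonincreasing in $|z|$, such that
$$
\zeta_*=f(\Psi),\qquad \Psi=\psi-q,\qquad \psi=\mathcal G\zeta_* .
$$
We shall see that $\Psi_z\ne0$ for $z\neq0$. With $\Gamma=\{\Psi=0\}$, define
$$
d\mu=f'(\Psi)\,d\nu+f_0\,\frac{r}{|\nabla\Psi|}\,d\mathcal H^1\big|_{\Gamma\setminus\{z=0\}},
\qquad Q(\phi)=\|\phi\|^2-\int\phi^2d\mu .
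$$
A priori $\mu$ may be infinite. The *index* of the ring is the supremum of the dimensions of spaces of compactly supported Lipschitz functions on which $Q$ is negative definite.

### 1.2 Previous results

Cao, Qin, Yu, Zhan and Zou [1] proved uniqueness and orbital stability in $X$ for sufficiently thin uniform rings. Cao, Lai, Qin, Zhan and Zou [2] did the same for thin rings with $f=\lambda t_+^a$, $a\ge2$. At the other extreme, Choi [5] proved the stability of Hill's vortex ($k=0$), and Cao, Qin, Zhan and Zou [3] that of Norbury's nearly spherical rings.

Outside these regimes, stability is known for *sets* of maximizers [2, 6]. This does not prevent a solution from drifting between different maximizers.

Most recently, Qin and Zhan [4] proved that the continuum of uniform rings issuing from Hill's vortex reaches every flux, with uniqueness for small and for large flux. They leave open uniqueness and simple connectedness at intermediate flux, and stability along the continuum. See also [7]. To my knowledge, stability of an individual ring with $k>0$ has been proved only in the thin and the nearly spherical regimes.

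### 1.3 New results

**Theorem A.** *Let $\zeta_*$ be a ring of index at most one, with data $(f,W,k)$.*

1. *(Stability.) There are $\epsilon_0,C>0$ with the following property. If $\zeta_0$ is admissible and $\epsilon=\|\zeta_0-\zeta_*\|_X\le\epsilon_0$, then for suitable shifts $\tau(t)$ the difference $\sigma(t)=\zeta(t)^{\tau(t)}-\zeta_*$ satisfies*
$$\sup_{t\ge0}\|\mathcal G\sigma(t)\|\le C\sqrt\epsilon .$$
*Moreover $\sup_{t\ge0}\|\sigma(t)\|_X\to0$ as $\epsilon\to0$, uniformly in $\zeta_0$.*

2. *(Local uniqueness.) Let $\zeta$ be a ring with data $(f,W',k')$ and the same $\kappa,P,E$ as $\zeta_*$. If $|W'-W|+|k'-k|+\|\zeta-\zeta_*\|_X$ is small enough, then $\zeta=\zeta_*$.*

3. *(Uniform rings.) If $f=\lambda\mathbf 1_{(0,\infty)}$, the cross-section $\{\Psi>0\}$ is bounded by a single $C^1$ Jordan curve. The condition on $E$ can be omitted in part 2, and in part 1 we also have $\sup_t\|(1+r^2)\sigma(t)\|_{L^1(\nu)}\le C\sqrt\epsilon$.*

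4. *(Global uniqueness.) If $f$ is convex on $\mathbb R$, no other ring of index at most one has the same data and the same $\kappa$ and $P$.*

The next theorem verifies the index hypothesis without any smallness assumption. Put
$$
J(u)=\int F(u-q)\,d\nu,\qquad N(\zeta)=k\kappa+\int F^*(\zeta)\,d\nu,\qquad \mathcal A=N+WP-E .
$$
Let $\mathcal C=\{0\le\zeta\not\equiv0:\ N+P<\infty\}$. A *ground state* is a minimizer of $\mathcal A$ on
$$\mathcal M=\{\zeta\in\mathcal C:\ 7E=3N+5WP\}.$$

**Theorem B.** *Let $f$ be any vorticity function and let $W,k>0$.*

1. *For every $\eta>0$, the Fraenkel–Berger problem [8] of maximizing $J$ on $\{\|u\|=\eta\}$ has a solution. Up to translation, every maximizer is the stream function of a ring of index at most one, with data $(\lambda f,W,k)$ for some $\lambda>0$.*

2. *Ground states exist. Up to translation, each is a ring of index at most one with data $(f,W,k)$.*

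3. *Suppose a ring minimizes $\mathcal A$ among the elements of $\mathcal C$ that have the same $\kappa$ and are supported in a fixed neighbourhood of its support. Then its index is at most one. The same holds with $P$ in place of $\kappa$.*

4. *Let $f$ be convex on $\mathbb R$. Up to translation, the maximizer in part 1 is unique for almost every $(\eta,W,k)$, and the ground state is unique for almost every $(W,k)$.*

All these rings are therefore individually orbitally stable. In particular:

**Corollary C.** *For all $\lambda,W,k>0$ there is an orbitally stable vortex ring $\lambda\mathbf 1_\Omega$ with speed $W$ and flux $k$, whose core $\Omega\subset\mathbb R^3$ is a solid torus.*

The thin rings of [1] maximize $E-WP$ over $0\le\zeta\le\lambda$ at fixed circulation [1, §4]. So Theorems A and B(3) contain the stability theorem of [1] and add a rate to it. By [4], the rings of Corollary C are Norbury's rings for small $\lambda k/W^2$, and the thin rings for large $\lambda k/W^2$.

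I do not prove global uniqueness of uniform rings at intermediate flux, nor that every ring on the continuum of [4] has index one.

**Method and credits.** The main new observation is Lemma 3. A perturbation that preserves circulation, impulse and axial centre has a stream function with at least three nodal domains. Index one forbids this for a solution of the linearized equation.

Proving nondegeneracy by combining Courant's theorem with orthogonality relations follows the spirit of C.-S. Lin [9] and Frank–Lenzmann [10]. The stability argument uses Arnold's energy–Casimir method in a dual form related to that of Wolansky–Ghil [11], with the index count of Grillakis–Shatah–Strauss [12]. The lift to $\mathbb R^5$ is due to Ni [13]. The idea that singular free boundary points are unstable is due to Monneau–Weiss [14].

## 2. Preliminaries

Hardy's inequality $\int u^2r^{-3}dx\le\|u\|^2$ and the planar Sobolev inequality on Whitney squares of $\Pi$ give
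$$
\int|u|^nr^{-2-n/2}\,dx\le C_n\|u\|^n,\qquad u\in H,\quad 2\le n<\infty. \tag{2.1}
$$
Any $u\in H^1_{\rm loc}(\Pi)$ for which both sides of Hardy's inequality are finite lies in $H$, as one sees by cutting off with functions of the hyperbolic distance. Hence $u\mathbf 1_\Omega\in H$ whenever $\Omega$ is a nodal domain of a continuous $u\in H$.

For $\sigma\in X$ and $u=\mathcal G\sigma$ we have
$$
\|u\|\le C\|\sigma\|_X,\qquad |u|\le Cr(1+r)^{1/2}\|u\|^{1/2}\|\sigma\|_X^{1/2}. \tag{2.2}
$$
The first bound follows from (2.1) with $n=6$ and from $\|r\sigma\|_{L^{6/5}(\nu)}\le C\|\sigma\|_X$. For the second, $(u/r)\cos\vartheta$ is the Newtonian potential of $r\sigma\cos\vartheta$ in $\mathbb R^3$, and its $L^6$ norm is at most $C\|u\|$. The interior estimate on a ball of radius $\rho\le C$ gives
$$|u|/r\le C\rho^{-1/2}\|u\|+C\rho^{1/2}(1+r)\|\sigma\|_X.$$
Take $\rho=\|u\|/((1+r)\|\sigma\|_X)$.

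Call a nonnegative function *symmetric* if it is even in $z$ and nonincreasing in $|z|$. By Cauchy–Schwarz, $\int u(r,z)^2dz\le\frac12r^2\|u\|^2$. Hence
$$
u(r,z)\le \tfrac12 r\|u\|\,|z|^{-1/2}\qquad\text{for symmetric }u\in H. \tag{2.3}
$$

By (1.1), $G$ is homogeneous of degree one and strictly decreasing in $s=|z-z'|$. So $\mathcal G$ preserves symmetry. Apply the strict Riesz inequality [15, Theorems 3.7 and 3.9] on each pair of vertical lines. It shows that Steiner symmetrization in $z$ strictly increases $E(\zeta)$, unless $\zeta$ is a translate of a symmetric function.

Now fix a ring. Then $\psi\in W^{2,n}_{\rm loc}$ for all finite $n$, and $\nabla\psi$ is locally log-Lipschitz. For $z>0$,
$$
\Psi_z(r,z)=\int_0^\infty\!\!\int_0^\infty\partial_sG(r,r',s)\,[\zeta_*(r',z-s)-\zeta_*(r',z+s)]\,r'\,ds\,dr'<0 . \tag{2.4}
$$
In particular, preimages of null sets under $\Psi$ are null. The strong maximum principle and (2.4) exclude a local maximum of $\Psi$ on $\Gamma$, so $\operatorname{supp}\zeta_*=\{\Psi\ge0\}$.

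Since $\psi\le Cr^2(1+|x|)^{-3}$, we can fix a closed rectangle $K\subset\Pi$ containing $\{\Psi\ge0\}$ in its interior, with
$$
\Psi\le-q/2\quad\text{outside }K. \tag{2.5}
$$

## 3. The free boundary and the second variation

**Lemma 1.** *Suppose the index is finite. Then $|\Psi|^{\gamma-1}\in L^m(K)$ for some $m>1$. If $f_0>0$, then also $\nabla\Psi\ne0$ on $\Gamma$.*

*Proof.* Suppose first that $f_0=0$. Then $f$ is locally Hölder, so $\Psi\in C^2$. In $z>0$ the function $-\Psi_z$ is a positive supersolution of $\mathcal L$, and it vanishes on $z=0$. Hopf's lemma gives $\Psi_{zz}(r,0)<0$.

At a critical point on $\Gamma$ the equation gives $\Psi_{rr}=-\Psi_{zz}$. Such points are therefore nondegenerate saddles, and there are finitely many. Each dyadic annulus about a saddle contributes $O(t)$ to the area of $\{|\Psi|<t\}$. So this area is $O(t|\log t|)$, and $|\Psi|^{-a}\in L^1(K)$ for all $a<1$.

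Now let $f_0>0$. It suffices to show that $\nabla\Psi\ne0$ on $\Gamma$.

*Step 1: $\mu$ is finite.* Otherwise there is $x_0$ with $\mu(B_\rho(x_0))=\infty$ for all $\rho$. Since $\mu$ has no atoms, $\mu(B_\rho\setminus B_{\rho'})\to\infty$ as $\rho'\to0$. There is a cutoff equal to one on this annulus and supported in $B_{2\rho}\setminus B_{\rho'/2}$, whose $H$ norm is bounded independently of small $\rho,\rho'$. We obtain infinitely many disjointly supported functions with $Q<0$, a contradiction.

*Step 2: $\{\Psi>0\}$ has finitely many components.* By (2.4), each component has the form $A=\{r_1<r<r_2,\ |z|<h(r)\}$, where $h$ is $C^1$ and tends to zero at both ends. Let $\Lambda$ be the graph of $h$. Test $\mathcal L\Psi=\zeta_*$ with $\min(\Psi/t,1)\mathbf 1_A$ and let $t\to0$. The coarea formula gives $\int_\Lambda|\nabla\Psi|\,d\mathcal H^1\le C|A|$. By Cauchy–Schwarz,
$$\mathcal H^1(\Lambda)^2\le C|A|\,\mu(\Lambda).$$
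Also $|A|\le2(r_2-r_1)\max h\le2\mathcal H^1(\Lambda)^2$. So $\mu(\Lambda)\ge c>0$ with $c$ independent of $A$, and Step 1 applies.

*Step 3.* Suppose $x_0\in\Gamma$ is critical. Then $x_0=(r_0,0)$, and by Step 2, $r_0$ is an endpoint of one of the intervals $(r_1,r_2)$. For small $s$, the circle $|x-x_0|=s$ therefore contains a point of $\{z=0\}$ where $\Psi>0$. Since $\Psi(r_0,s)<0$, the circle meets $\Gamma\cap\{z>0\}$. On this circle $|\nabla\Psi|\le Cs|\log s|$. Thus
$$\mu(K)\ge c\int_0^{s_0}\frac{ds}{s|\log s|}=\infty,$$
contradicting Step 1. ∎

When the index is finite, Lemma 1 shows that the restriction $R:H\to L^2(\mu)$ is compact. So $Q$ extends to $H$ with the same index, which is the number of eigenvalues of $R^*R$ above $1$. Testing against $\mathcal G\phi$ with $\phi\in C_c^\infty$ shows that $R^*g=\int G(\cdot,x')g\,d\mu$. The chain rule gives the identity of measures
$$
(\nabla\zeta_*)\,\nu=(\nabla\Psi)\,\mu. \tag{3.1}
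$$
Differentiate the identities $\mathcal G\zeta_*^\tau=\psi^\tau$ and $\mathcal G[\zeta_*(t\,\cdot)]=t^{-4}\psi(t\,\cdot)$ in the sense of distributions. By (3.1),
$$
R^*\psi_z=\psi_z,\qquad R^*(x\cdot\nabla\Psi)=x\cdot\nabla\psi-4\psi. \tag{3.2}
$$
In particular $\psi_z\in H$, and $\psi_z\in\ker Q:=\ker(1-R^*R)$.

For a continuous weight $0\le\chi\le1$ put
$$B_\chi(\phi)=\int_K\chi\,[F(\Psi+\phi)-F(\Psi)-f(\Psi)\phi]\,d\nu,\qquad B=B_1.$$
The integrand is nonnegative.

**Lemma 2.** *Suppose that the index is finite, or that $\chi$ vanishes near $z=0$. For $\phi\in H^1(K)$ with $|\phi|\le\delta$,*
$$\Big|B_\chi(\phi)-\tfrac12\int\chi\phi^2d\mu\Big|\le o(1)\,\|\phi\|^2_{H^1(K)},$$
*where $o(1)\to0$ as $\delta\to0$, uniformly in $\phi$.*

*Proof.* In either case the conclusions of Lemma 1 hold near $K\cap\operatorname{supp}\chi$. Write $f=g+f_0\mathbf 1_{(0,\infty)}$ and treat the two terms separately.

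The error due to $g$ is at most $\frac12\int_K\chi V_\delta\phi^2d\nu$, where
$$V_\delta=\sup_{0<|t|\le\delta}\Big|\frac{g(\Psi+t)-g(\Psi)}t-g'(\Psi)\Big|.$$
We have $V_\delta\to0$ almost everywhere. Also $V_\delta\le C|\Psi|^{\gamma-1}$: use the bound on $g'$ if $|t|\le|\Psi|/2$, and the $\gamma$-Hölder continuity of $g$ otherwise. So $\chi V_\delta\to0$ in $L^m(K)$, and the Hölder and Sobolev inequalities give the claim for this term.

For the jump, use the flow of a smooth vector field transversal to $\Gamma$ to introduce $C^1$ coordinates $(y,t)$ with $y\in\Gamma$ and $t=\Psi$. Then $d\nu=j\,d\mathcal H^1(y)\,dt$, where $j$ is continuous and $j(y,0)=r/|\nabla\Psi|$. Up to the factor $f_0\chi$, the integrand is $(\phi-|t|)_+$ for $t<0$ and $(-\phi-t)_+$ for $t>0$. It vanishes for $|t|>\delta$.

Put $a(y)=\phi(y,0)$ and $e(y)=\int_{-\delta}^\delta|\partial_t\phi|\,dt$. The integral in $t$ lies between the two numbers
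$$\tfrac12(a\mp e)_+^2+\tfrac12(-a\mp e)_+^2 ,$$
so it differs from $a^2/2$ by at most $|a|e+e^2$. Finally $\|a\|_{L^2}\le C\|\phi\|_{H^1}$, $\|e\|_{L^2}\le C\sqrt\delta\,\|\phi\|_{H^1}$, and $\chi j$ is uniformly continuous. ∎

## 4. Nondegeneracy

**Lemma 3.** *Let $\sigma$ be a finite signed measure on $K$ with*
$$\int d\sigma=\int r^2d\sigma=\int r^2z\,d\sigma=0 .$$
*Suppose that $\phi=\int G(\cdot,x')\,d\sigma$ is continuous and does not vanish identically outside $K$. Then $\{\phi>0\}$ and $\{\phi<0\}$ are nonempty, and at least one of them is disconnected.*

*Proof.* Regard $v=\phi/r^2$ as a function on $\mathbb R^4\times\mathbb R$, with $r$ the radius in $\mathbb R^4$. By the second formula in (1.1), $v$ is a Newtonian potential in $\mathbb R^5$. It is harmonic away from the revolution of $K$, and in particular across the axis. On the axis,
$$v(0,z)=\frac14\int\frac{r'^2\,d\sigma(x')}{(r'^2+(z-z')^2)^{3/2}},$$
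and therefore
$$
\int_{\mathbb R}v(0,z)\,dz=\tfrac12\int d\sigma=0. \tag{4.1}
$$

For large $\rho=|x|$ we have the multipole expansion
$$v=\sum_{l\ge0}c_l\,\rho^{-3-l}\,C_l(z/\rho).$$
Here $C_l=C_l^{(3/2)}$ is the Gegenbauer polynomial. It has $l$ simple zeros in $(-1,1)$, and $C_l(1)>0$. The first two coefficients are $c_0=\frac14\int r^2d\sigma=0$ and $c_1=\frac14\int r^2z\,d\sigma=0$. By analyticity in the connected set $\Pi\setminus K$, not all $c_l$ vanish. Let $l\ge2$ be the first index with $c_l\neq0$. We may assume $c_l>0$.

If $l\ge3$, there are four rays, in angular order, on which $v$ eventually has alternating signs.

If $l=2$, then $v>0$ near both ends of the axis, and $v<0$ far out on the ray $z=0$. By (4.1), $v(0,z_0)<0$ for some $z_0$.

In both cases, $v$ has signs $+,-,+,-$ at four points in cyclic order on the boundary of every large half-disc. Suppose both sign sets are connected. Fix a path in each set joining the corresponding pair of points. Then enlarge the half-disc until it contains both paths, extending the paths along the rays. We obtain disjoint paths in a closed topological disc that join interlaced pairs of boundary points. This is impossible. ∎

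We use the following form of planar unique continuation [16]. If $V\in L^m_{\rm loc}$ with $m>1$, an $H^1_{\rm loc}$ solution of $\mathcal Lw=Vw$ on a connected open subset of $\Pi$ that vanishes on a nonempty open set is zero.

For the rest of this section and in Section 5, the index is at most one.

**Lemma 4.** *Elements of $\ker Q$ are continuous, and a nonzero element cannot vanish on a nonempty open set. Consequently, there is no two-dimensional subspace of $H$ on which $Q\le0$ and whose elements all vanish on one nonempty open set.*

*Proof.* Let $w\in\ker Q$. By Lemma 1 and the Sobolev and trace theorems, $w\mu\in W^{-1,n}_{\rm loc}$ for some $n>2$. So $w\in W^{1,n}_{\rm loc}$ is continuous.

Suppose the interior $O$ of $\{w=0\}$ is nonempty. If $f_0=0$, unique continuation gives $w=0$. If $f_0>0$, it shows that $\partial O\cap\Pi\subset\Gamma$. A point of $\partial O\cap\Gamma$ has a neighbourhood that $\Gamma$ cuts into two connected pieces. On one of them $w=0$, and hence $w=0$ on the separating arc. The singular part of $w\mu$ thus vanishes in this neighbourhood, and unique continuation gives $w=0$ on all of it. So $O$ has no boundary in $\Pi$, and $w=0$.

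A subspace as in the statement would contain some $w\ne0$ orthogonal to the eigenvector of $R^*R$ with eigenvalue above $1$, if there is one. Then $Q(w)\le0$ forces $w\in\ker Q$, a contradiction. ∎

**Proposition 5.** *If $\phi\in\ker Q$ and $\int\phi\,d\mu=\int r^2\phi\,d\mu=0$, then $\phi\in\mathbb R\psi_z$.*

*Proof.* By parity, $\psi_z$ satisfies both conditions. By (3.1), $\int r^2z\,\psi_z\,d\mu=-2P\ne0$. After subtracting a multiple of $\psi_z$, we may therefore assume $\int r^2z\,\phi\,d\mu=0$.

Suppose $\phi\ne0$. By Lemma 4, Lemma 3 applies to $\sigma=\phi\mu$. So $\phi$ has three distinct nodal domains $\Omega_1,\Omega_2,\Omega_3$. The functions $\phi_i=\phi\mathbf 1_{\Omega_i}$ are $Q$-orthogonal, and $Q(\phi_i)=Q(\phi,\phi_i)=0$. The span of $\phi_1,\phi_2$ vanishes on $\Omega_3$, contradicting Lemma 4. ∎

Let $Y=\operatorname{span}\{1,r^2,\psi\}\subset L^2(\mu)$.

**Proposition 6.** *There is $\theta<1$ such that*
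$$\min_{y\in Y}\int(u+y)^2d\mu\le\theta\|u\|^2\qquad\text{for all }u\in H\text{ with }\langle u,\psi_z\rangle=0 .$$

*Proof.* Let $T=RR^*$ and $\beta(g,h)=\int(g-Tg)h\,d\mu$. The operators $T$ and $R^*R$ have the same nonzero eigenvalues, so $\beta$ has index at most one.

Let $g_0=x\cdot\nabla\Psi$. By (3.2),
$$(1-T)g_0=y_0:=4\psi-Wr^2=4\Psi+4k+Wr^2\in Y.$$
Use (3.1) and the identity $\int\zeta_*\,x\cdot\nabla\Psi\,d\nu=-3\int F(\Psi)\,d\nu$ to get
$$
\begin{aligned}
\beta(g_0,g_0)&=-\int\zeta_*(3y_0+x\cdot\nabla y_0)\,d\nu\\
&=-12\int\big(\Psi f(\Psi)-F(\Psi)\big)d\nu-12k\kappa-10WP<0 .
\end{aligned}
$$
Hence $\beta\ge0$ on the $\beta$-orthogonal complement of $g_0$, which is $y_0^\perp$. If $g\in y_0^\perp$ and $\beta(g,g)=0$, then $\beta(g,\cdot)$ vanishes on $y_0^\perp$ and on $g_0$. So $Tg=g$.

Let $\mathsf P$ be the orthogonal projection of $L^2(\mu)$ onto $Y^\perp$. The minimum in the statement is $\langle Su,u\rangle$, where $S=R^*\mathsf PR$ is compact and self-adjoint. By parity, $S\psi_z=\psi_z$.

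Suppose $Su=\theta' u$ with $u\ne0$ and $\theta'\ge1$. Then $g=\mathsf PRu$ is a nonzero element of $Y^\perp$, $R^*g=\theta'u$, and
$$\beta(g,g)=(1-\theta')\int g^2d\mu .$$
Thus $\theta'=1$ and $g=Tg=Ru$. So $u\in\ker Q$, and $u$ is orthogonal to $1$ and $r^2$ in $L^2(\mu)$. By Proposition 5, $u\in\mathbb R\psi_z$. By compactness, the norm of $S$ on $\psi_z^\perp$ is less than one. ∎

## 5. Proof of Theorem A

Let $M=1+\max\Psi$, and for $s\ge0$ put $\Phi(s)=\sup_{t\le M}(st-F(t))$. This function is nonnegative and $M$-Lipschitz, and $\Phi(0)=0$. Therefore
$$\mathcal A_M(\zeta)=\int\big(q\zeta+\Phi(\zeta)\big)d\nu-E(\zeta)$$
is conserved by the flow and is Lipschitz on bounded sets of nonnegative functions in $X$.

For $0\le\zeta\in X$ write $\sigma=\zeta-\zeta_*$ and $u=\mathcal G\sigma$. Let $\Delta$ denote the increment of a functional from $\zeta_*$ to $\zeta$. Then
$$
\Delta\mathcal A_M=D-\tfrac12\|u\|^2,\qquad D=\int\big[\Phi(\zeta)-\Phi(\zeta_*)-\Psi\sigma\big]d\nu . \tag{5.1}
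$$
For $t\le M$ we have $\Phi(s)\ge st-F(t)$, with equality if $s=f(t)$. So the integrand of $D$ is nonnegative.

If $\sup|\phi|/q$ is small, then $\Psi+\phi\le M$ everywhere and $\Psi+\phi<0$ outside $K$. Taking $t=\Psi+\phi$ gives
$$
D\ge\int\sigma\phi\,d\nu-B(\phi),\qquad\text{with equality if }\zeta=f(\Psi+\phi). \tag{5.2}
$$

Suppose now that
$$\|\zeta\|_X\le\|\zeta_*\|_X+1,\qquad\langle u,\psi_z\rangle=0,\qquad\|u\|\le\delta .$$
Choose a minimizer $y=a+br^2+c\psi$ in Proposition 6, with $|a|+|b|+|c|\le C\|u\|$. In the uniform case $\psi=q$ on $\operatorname{supp}\mu$, so we take $c=0$. Put
$$\ell=\int(u+y)^2d\mu\le\theta\|u\|^2 .$$
By (2.2), $|u+y|\le C\sqrt\delta\,q$. Moreover
$$\int\sigma(u+y)\,d\nu=\|u\|^2+e-\tfrac c2\|u\|^2,\qquad e:=a\,\Delta\kappa+2b\,\Delta P+c\,\Delta E .$$
Apply (5.2) and Lemma 2 to $\phi=(1+s)(u+y)$, where $0\le s\le1$. As $\delta\to0$,
$$
D\ge(1+s)(\|u\|^2+e)-\tfrac12(1+s)^2\ell-o(1)\|u\|^2. \tag{5.3}
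$$

### Part 1

Take $s=0$ in (5.3), use (5.1), and fix $\delta$ small. We obtain
$$
\frac{1-\theta}4\|u\|^2\le\Delta\mathcal A_M+C\big(|\Delta\kappa|^2+|\Delta P|^2+|\Delta E|^2\big). \tag{5.4}
$$

Let $d(\zeta)=\inf_\tau\|\mathcal G\zeta^\tau-\psi\|$. If $d(\zeta)\le\delta<\|\psi\|$, the infimum is attained, because translates tend weakly to zero. Since $\psi_z\in H$, the minimizing translate satisfies $\langle u,\psi_z\rangle=0$. So (5.4) holds with $\|u\|=d(\zeta)$.

Along the flow, $\|\zeta(t)\|_X$ is constant. The right side of (5.4) is constant and at most $C\epsilon$. The function $d(\zeta(t))$ is continuous and initially at most $C\epsilon$. For small $\epsilon_0$ it therefore never reaches $\delta$, and $d(\zeta(t))\le C\sqrt\epsilon$ for all $t$. Let $\tau(t)$ be a minimizing shift. By (5.1), we also have $D\le C\epsilon$.

To prove convergence in $X$, take solutions with $\epsilon_n\to0$ and arbitrary times. Let $\zeta_n$ be the shifted solutions at these times. Since $\mathcal G\zeta_n\to\psi$ in $H$, we have $\zeta_n\rightharpoonup\zeta_*$ in $L^2(\nu)$. The $L^2$ norms converge by conservation, so the convergence is strong. This controls the weighted $L^1$ norm on $K$. Outside $K$, (2.5) gives $\int_{\Pi\setminus K}q\zeta_n\,d\nu\le2D\to0$. Thus $\zeta_n\to\zeta_*$ in $X$.

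### Part 2

Both rings are even, so $\langle u,\psi_z\rangle=0$. By hypothesis $e=0$. In the uniform case this needs no assumption on $E$, because $c=0$.

We have $\zeta=f(\Psi+\phi)$ with $\phi=u+(k-k')+\frac12(W-W')r^2$. The equality case of (5.2) gives $D=\|u\|^2-B(\phi)$. Since $1$ and $r^2$ are independent in $L^2(\mu)$,
$$\|\phi\|^2_{H^1(K)}\le C\Big(\|u\|^2+\int\phi^2d\mu\Big).$$
Also $\int\phi^2d\mu\ge\ell$. Lemma 2 therefore yields
$$D\le\|u\|^2-\tfrac12\ell+o(1)\|u\|^2,$$
where $o(1)\to0$ with the quantity assumed small in part 2. Comparison with (5.3) gives
$$s\|u\|^2\le s\,(1+s/2)\,\theta\|u\|^2+o(1)\|u\|^2 .$$
Fix $s>0$ with $(1+s/2)\theta<1$. Then $u=0$.

### Part 3

Here $\Phi(s)=M(s-\lambda)_+$. Inspecting the integrand in (5.1) gives
$$D\ge\int(\zeta-\lambda)_+\,d\nu+\int|\Psi|\,|\min(\zeta,\lambda)-\zeta_*|\,d\nu .$$
By Lemma 1, $\nu\{|\Psi|<t\}\le Ct$ for small $t$. Together with (2.5), this gives $\|(1+r^2)\sigma\|_{L^1(\nu)}\le C(t+D/t)$. Take $t=\sqrt\epsilon$ to obtain the rate.

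By (2.4) and Lemma 1, it remains to show that $\{\Psi>0\}$ is connected. Let
$$w=r^2\partial_r(\Psi/r^2)=\Psi_r-2\Psi/r.$$
We have $\mathcal L(r^2U)=-(U_{rr}+3U_r/r+U_{zz})$. Differentiating this with $U=\Psi/r^2$ gives
$$\mathcal Lw+3r^{-4}w=\partial_r\zeta_* .$$
Since $w=\Psi_r$ on $\Gamma$, (3.1) gives $(\partial_r\zeta_*)\nu=w\mu$. For any nodal domain $\Omega\Subset\Pi$ of $w$, it follows that
$$Q(w\mathbf 1_\Omega)=-3\int_\Omega r^{-4}w^2d\nu<0 .$$
So there is at most one such domain.

With $v=\psi/r^2$ we have $w=2k/r+r^2v_r$ and $|v_r|\le C(1+|x|)^{-4}$. Hence $w>0$ outside a compact subset of $\Pi$. It follows that $\{w<0\}$ is connected and relatively compact.

Suppose two components of $\{\Psi>0\}$ meet $z=0$ in $(r_1,r_2)$ and $(r_3,r_4)$, with $r_2\le r_3$. By Lemma 1, $w$ is negative at $(r_2,0)$ and $(r_4,0)$, and positive at $(r_3,0)$. Join the first two points by a path in $\{w<0\}$. Since $w$ is even, we may take this path in $z\ge0$. With its mirror image it forms a loop that winds around $(r_3,0)$. The nodal domain containing $(r_3,0)$ is then a second relatively compact one, a contradiction.

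### Part 4

Let $\zeta_1\ne\zeta_2$ be two such rings, and put $\phi=\psi_1-\psi_2$. Since $f$ is convex, $\mathcal L\phi=V\phi$ with $V$ bounded. By unique continuation, $\phi$ does not vanish on an open set. The measure $(\zeta_1-\zeta_2)\nu$ satisfies the three conditions of Lemma 3, the last by parity.

After exchanging the rings if necessary, $\{\phi>0\}$ therefore has two distinct components $\Omega_1,\Omega_2$, and $\{\phi<0\}$ is nonempty. On $\{\phi>0\}$, convexity gives $V\le f'(\Psi_1)$. For the form $Q_1$ of the first ring,
$$Q_1(\phi\mathbf 1_{\Omega_i})=\int_{\Omega_i}\big(V-f'(\Psi_1)\big)\phi^2d\nu\le0,\qquad i=1,2 .$$
These two functions are $Q_1$-orthogonal and vanish on $\{\phi<0\}$. This contradicts Lemma 4. ∎

## 6. Proof of Theorem B

### 6.1 Three estimates

On $\{u\ge q\}$ we have $1+r^2\le Cu$. Hence $u^jr\le Cu^nr^{-2-n/2}$ there, whenever $j+\frac32+\frac n4\le n$. By (2.1), for every $j\geq 0$ and all large $n$,
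$$
\int_{\{u\ge q\}}u^j\,d\nu\le C\|u\|^n. \tag{6.1}
$$
In particular, $J(u)\le C\|u\|^n$ for some $n>2$. Also, every measurable selection of $\partial F(u-q)$ lies in $X$ and has $N<\infty$.

Next, let $u_i$ be bounded in $H$ and converge almost everywhere to $u$. Then
$$
|u_i|\le Cr|z|^{-1/2}\text{ for all }i\quad\Longrightarrow\quad J(u_i)\to J(u). \tag{6.2}
$$
Indeed, $q\ge cr$, so the sets $\{u_i\ge q\}$ lie in a fixed strip $|z|\le C$. By (6.1), the functions $(1+r^2)F(u_i-q)$ are bounded in $L^2(\nu)$, so they converge weakly to their pointwise limit. The function $(1+r^2)^{-1}$ lies in $L^2(\nu)$ of the strip, and (6.2) follows.

Finally, Young's inequality gives, for $\zeta\in\mathcal C$ and $L>0$,
$$
L\int\zeta|u|\,d\nu\le N(\zeta)+WP(\zeta)+J(L|u|). \tag{6.3}
$$
Thus $\zeta$ is a bounded functional on $H$, and $E(\zeta)<\infty$.

We shall also use the following fact.

**(R)** *If $\zeta\not\equiv0$ is symmetric, $\psi=\mathcal G\zeta\in H$, and $\zeta\in\partial F(\psi-q)$ almost everywhere, then $\zeta$ is a ring.*

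To see this, note that $\zeta\in X$ by (6.1). By (2.2) and (2.3), the set $\{\psi\ge q\}$ is relatively compact in $\Pi$, and $\psi$ is bounded on it. So $\zeta$ is bounded with compact support, and (2.4) holds. Then $\{\psi=q\}$ is null, and $\zeta=f(\psi-q)$ almost everywhere.

### 6.2 Fraenkel–Berger maximizers are rings

The supremum of $J$ on $\{\|u\|\le\eta\}$ is positive, because $H$ contains locally unbounded functions. Steiner symmetrization of $|u|$ does not increase the norm or decrease $J$. So the supremum is attained, by (2.3) and (6.2). Maximizers lie on the sphere, since $t\mapsto J(tu)$ is strictly increasing for $t>0$ once it is positive.

Let $\psi$ be any maximizer and put $\xi=f(\psi-q)\not\equiv0$. By convexity, $J(u)\ge J(\psi)+\langle\mathcal G\xi,u-\psi\rangle$. So $\psi$ maximizes $\langle\mathcal G\xi,\cdot\rangle$ on the sphere. That is, $\psi=\lambda\mathcal G\xi$ with $\lambda>0$.

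Young's inequality gives
$$J(\psi)\ge\eta\|\mathcal G\zeta\|-N(\zeta)-WP(\zeta)\qquad(\zeta\in\mathcal C),$$
with equality at $\zeta=\xi$. Hence symmetrization cannot increase $E(\xi)$, and $\xi$ is symmetric after a translation. By (R), $\lambda\xi$ is a ring with data $(\lambda f,W,k)$.

### 6.3 Ground states exist and are rings

For $\zeta\in\mathcal C$,
$$\mathcal A(\zeta(\cdot/t))=t^3N+t^5WP-t^7E .$$
This function of $t>0$ has a unique critical point, a nondegenerate maximum. It lies at $t=1$ exactly when $\zeta\in\mathcal M$. Let $\mathcal S(\zeta)$ be the maximum value. It is a smooth function of $(N,WP,E)$, strictly increasing in the first two variables and strictly decreasing in the third. On $\mathcal M$ its gradient is $(1,1,-1)$. Moreover $\inf_{\mathcal C}\mathcal S=\inf_{\mathcal M}\mathcal A$.

Take a symmetric minimizing sequence $\zeta_i\in\mathcal M$. On $\mathcal M$ we have $\mathcal A=(4N+2WP)/7$, so $N$, $P$ and $E$ are bounded along the sequence. Also $N+WP\le7E/3$. So (6.3) with $L=2$ and $u=\mathcal G\zeta_i$ gives $4E\le\frac73E+CE^{n/2}$, and hence $E(\zeta_i)\ge c>0$.

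The growth bound on $f$ implies $s^{1+1/p}\le C(s+F^*(s))$. Along a subsequence, therefore, $\zeta_i\rightharpoonup\zeta$ in $L^{1+1/p}(\nu)$, and $\psi_i=\mathcal G\zeta_i\to\psi=\mathcal G\zeta$ weakly in $H$ and almost everywhere. By (2.3), (6.2) and (6.3),
$$\limsup_i|\langle\psi_i,\psi_i-\psi\rangle|\le C/L\qquad\text{for every }L>0 .$$
So $\psi_i\to\psi$ strongly, and $\zeta\not\equiv0$. Since $N$ and $P$ are weakly lower semicontinuous, $\zeta$ minimizes $\mathcal S$. A dilate of $\zeta$ is a ground state.

Now let $\zeta$ be any ground state. By the strict Riesz inequality, it is symmetric after a translation. Put $\Psi=\mathcal G\zeta-q$ and $\zeta'=f(\Psi)$. Compare $\mathcal S$ at $\zeta$ and at $\zeta+t(\zeta'-\zeta)$, use the convexity of $N$, and let $t\downarrow0$. This gives
$$\int\big(F^*(\zeta)-\Psi\zeta\big)d\nu\le\int\big(F^*(\zeta')-\Psi\zeta'\big)d\nu=-\int F(\Psi)\,d\nu .$$
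So equality holds almost everywhere in Young's inequality, which means $\zeta\in\partial F(\Psi)$. By (R), $\zeta$ is a ring.

### 6.4 The index

Let $\zeta_*$ be a ring as in part 1, 2 or 3. In part 1, replace $f$ by $\lambda f$. Suppose that $Q$ is negative definite on a two-dimensional space $V$ of compactly supported Lipschitz functions.

By monotone convergence and compactness of the unit circle of $V$, there is a weight $\chi$, vanishing near $z=0$, such that
$$Q_\chi(\phi)=\|\phi\|^2-\int\chi\phi^2d\mu$$
is negative definite on $V$. Let $e_1$ be the absolute value of a nonzero element of $V$. Choose $0\ne e_2\in V$ that is $Q_\chi$-orthogonal to $e_1$. Then $Q_\chi$ is negative definite on the span of $e_1$ and $e_2$.

Put $I(u)=\frac12\|u\|^2-J(u)$ and $\phi_\alpha=t(e_1\cos\alpha+e_2\sin\alpha)$ for $0\le\alpha\le\pi$. By Lemma 2, for small $t>0$ and all $\alpha$,
$$
I(\psi+\phi_\alpha)-I(\psi)=\tfrac12\|\phi_\alpha\|^2-B(\phi_\alpha)\le\tfrac12Q_\chi(\phi_\alpha)+o(t^2)<0. \tag{6.4}
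$$

*Part 1.* Since $\int e_1^2d\mu>0$, we have $\langle\psi,e_1\rangle=\int\zeta_*e_1\,d\nu>0$. So for small $t$, the quantity $\|\psi+\phi_\alpha\|-\eta$ has opposite signs at $\alpha=0$ and $\alpha=\pi$. At a zero of this quantity, (6.4) gives $J(\psi+\phi_\alpha)>J(\psi)$, a contradiction.

*Parts 2 and 3.* Let
$$\mathcal Z=\{(\alpha,\zeta):\ 0\le\alpha\le\pi,\ \zeta\in\partial F(\Psi+\phi_\alpha)\text{ a.e.}\}.$$
With the weak topology of $L^2(K)$ in the second factor, $\mathcal Z$ is compact. Its fibres over $[0,\pi]$ are nonempty and convex, so it is connected. The functionals $\kappa$, $P$ and $E$ are continuous on $\mathcal Z$. So is $N$, because $F^*(\zeta)=\zeta(\Psi+\phi_\alpha)-F(\Psi+\phi_\alpha)$ there. The same identity and (6.4) give, on $\mathcal Z$,
$$
\mathcal A(\zeta)=I(\psi+\phi_\alpha)-\tfrac12\|\psi+\phi_\alpha-\mathcal G\zeta\|^2<I(\psi)=\mathcal A(\zeta_*).
$$
These functions $\zeta$ are supported in $\{\Psi\ge-Ct\}$, which shrinks to $\operatorname{supp}\zeta_*$ as $t\to0$. To reach a contradiction, it suffices to find a point of $\mathcal Z$ that satisfies the constraint.

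The difference $\sigma=f(\Psi+\phi_\alpha)-\zeta_*$ is nonnegative for $\alpha=0$ and nonpositive for $\alpha=\pi$. By connectedness, each of $\Delta\kappa$ and $\Delta P$ vanishes somewhere on $\mathcal Z$. This proves part 3.

For part 2, note that $F^*(\zeta)-F^*(\zeta_*)$ lies between $\Psi\sigma$ and $(\Psi+\phi_\alpha)\sigma$. As $t\to0$ we have $\sigma\to0$ in $X$, so $\mathcal G\sigma\to0$ uniformly on $K$ by (2.2). Hence, for $\alpha=0$ and $\alpha=\pi$,
$$\Delta(7E-3N-5WP)=\int\sigma\,\big(4\Psi+4k+Wr^2+o(1)\big)\,d\nu .$$
The bracket is positive on $\operatorname{supp}\sigma$ for small $t$. So this increment is nonnegative at one end and nonpositive at the other. Thus some point of $\mathcal Z$ lies in $\mathcal M$, which proves part 2.

### 6.5 Uniqueness for convex $f$

The function
$$m(\eta,W,k)=\sup_{\|u\|=1}\int F\big(\eta u-k-\tfrac12Wr^2\big)\,d\nu$$
is finite and convex on $(0,\infty)^3$, so it is differentiable almost everywhere. A Fraenkel–Berger maximizer with vorticity $\zeta=\lambda f(\Psi)$ supplies the subgradient $\lambda^{-1}(\eta,-P(\zeta),-\kappa(\zeta))$. At a point of differentiability, all maximizers therefore have the same $\lambda$, $P$ and $\kappa$. By Theorem A(4), they agree up to translation.

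Similarly, the ground state level $c(W,k)=\min_{\mathcal C}\mathcal S$ is nondecreasing in each variable. So both partial derivatives exist almost everywhere. For a ground state $\zeta$ at such a point $(W,k)$, the smooth function $(W',k')\mapsto\mathcal S_{W',k'}(\zeta)$ touches $c$ from above. Hence $(\partial_Wc,\partial_kc)=(P(\zeta),\kappa(\zeta))$, and Theorem A(4) applies again. ∎

Corollary C follows from Theorem B(2) and Theorem A(1), (3).
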